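\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\P{\mathbb P}
\def\cO{\mathcal O}
\def\cM{\mathcal M}
\def\cJ{\mathcal J}
\def\kp{\mathfrak p}
\def\kq{\mathfrak q}
\def\km{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On the cohomological dimension of fields of meromorphic functions on Stein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the field of meromorphic functions on an irreducible Stein space of dimension $n$ has finite cohomological $\ell$-dimension for every prime $\ell$, with a bound depending only on $n$ and $\ell$. This is a form of Artin vanishing at the generic point, with no compactness hypothesis and no restriction on the dimension. The main tool is a Tsen--Lang principle for meromorphic functions.
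\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Artin vanishing at the generic point}

Let $S$ be a reduced irreducible Stein space of dimension $n$. The cohomology of $S$ vanishes in degrees $>n$, and so does that of the complement of any hypersurface. Benoist extended these vanishing theorems in \cite{Artin}, in order to study the arithmetic of the field $\cM(S)$ of meromorphic functions. The central question about this field is whether its Galois cohomology vanishes in the same range.

The answer is positive in dimension $1$ (M.~Artin) and in dimension $2$ (Benoist, see \cite[\S 0.1]{Surf} for both cases). In any dimension, it is positive for germs of meromorphic functions along a Stein compact set \cite{Comp}. The \'etale cohomology of the ring $\cO(S)$ has also been computed \cite{Alg}. These last two results do not control $\cM(S)$, because the divisor of a meromorphic function can become arbitrarily singular at infinity. The generic comparison theorem of \cite{Surf}, which would control it, is recorded in \cite{Alg} as open beyond surfaces.

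We prove that the Galois cohomology of $\cM(S)$ does vanish in high degrees, in all dimensions and at all primes.

\begin{thm}[Theorem \ref{thcd}]
\label{main}
For every $n\geq 0$ and every prime $\ell$, there is an integer $c(n,\ell)$ such that $\cd_\ell\cM(S)\leq c(n,\ell)$ for all reduced irreducible Stein spaces $S$ of dimension $n$.
\end{thm}

By standard properties of cohomological dimension \cite[II.4]{Serre}, extensions of $\cM(S)$ of finite transcendence degree also have finite $\ell$-dimension. If $S$ carries an antiholomorphic involution and $\ell$ is odd, the bound $c(n,\ell)$ holds for the field of invariant meromorphic functions.

We do not obtain the expected value $c(n,\ell)=n$: our bound is much larger. The proof goes through solving homogeneous equations. At odd primes, this route is not known to give the optimal bound even for $C_n$ fields, where this is a question of Serre; see \cite{KM}.

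\subsection{A Tsen--Lang principle}

Fix a degree $d\geq 2$. A \emph{system} on a scheme $Y$ is a homogeneous polynomial map $F:\Lambda\to W$ of degree $d$ between coherent sheaves. A zero of $F$ is \emph{smooth} if the differential of $F$ is onto there. The system is \emph{good} if it has a smooth zero at every geometric point of $Y$.

Let $Y$ be quasi-projective over $\C$, with projective compactification $\overline Y$. We call a point $\varphi\in Y(\cM(S))$ \emph{tame} if the closure of its graph in $S\times\overline Y$ lies in $S\times Y$. In other words, $\varphi$ becomes a holomorphic map to $Y$ on a proper modification of $S$.

\begin{thm}[Theorem \ref{thTL}]
\label{TL}
For all $N$ and $d$, there is an integer $M$ with the following property. Let $S\subset\C^N$ be an irreducible closed analytic subset. Let $F_j:\Lambda_j\to W$, for $1\leq j\leq M$, be good systems of degree $d$ on a quasi-projective $\C$-scheme $Y$. Then $\sum_jF_j(v_j)$ has a smooth zero over every tame point of $Y(\cM(S))$.
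\end{thm}

The integer $M$ depends neither on $Y$ nor on the number of equations. This is what allows an induction on $\dim S$. Near an analytic subset $Z\subset S$, the problem lives on a projective scheme over $\cM(Z)$. Taking global sections turns it into a system over $\cM(Z)$, with many more equations, which is pulled back from a Hilbert scheme by a tame point.

To deduce Theorem \ref{main}, we rewrite a long symbol as $\{b_1,\dots,b_m\}$, in such a way that only boundedly many of the $b_j$ vanish at any point of a suitable modification of $S$. Theorem \ref{TL} then shows that $\sum b_jx_j^\ell$ is isotropic, which kills the symbol.

Several ideas are borrowed. Working with disjoint groups of variables goes back to Brauer \cite{Brauer}, and taking global sections to Lang \cite{Lang}. Section \ref{secentire} uses peak sections in the spirit of Donaldson \cite{Don}, and Section \ref{secmero} uses Tougeron's form of Newton's method \cite{Tou}. Forms that annihilate a symbol, as in Lemma \ref{neutral}, are the tool of Krashen and Matzri \cite{KM}.

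\section{Systems on projective schemes}
\label{secproj}

\subsection{Blocks}

All schemes are over $\C$. Formally, a system is a linear map $\Sym^d\Lambda\to W$. We write $F(v)$ for the image of $v^d$, and $D_vF:\Lambda\to W$ for the differential. Systems can be pulled back. They can also be twisted by a line bundle $L$, giving $\Lambda\otimes L\to W\otimes L^d$. A \emph{smooth zero} on $Y$ is a global section $v$ with $F(v)=0$ such that the map of sheaves $D_vF$ is onto.

Over a complete noetherian local ring, Newton's method lifts a smooth zero over the residue field to a smooth zero. We refer to this as Hensel's lemma. On a scheme of finite type over $\C$, goodness is a constructible condition and can be checked at closed points.

We consider finitely many systems $F_j:\Lambda_j\to W$ with the same target, called \emph{blocks}, and their sum $F:\Lambda=\bigoplus\Lambda_j\to W$. A statement holds \emph{with enough blocks} if it holds as soon as their number exceeds a constant that depends only on $d$ and on the dimensions involved. We often divide the blocks into a bounded number of groups, and apply such a statement to the sum of each group.

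\begin{lem}
\label{frames}
Let $X$ be projective over a noetherian ring $A$. Let $L$ be ample, and let $t_0,\dots,t_m\in H^0(X,L)$ have no common zero. Consider enough blocks $F_\alpha$, with sections $u_\alpha$ of $\Lambda_\alpha\otimes L^{k_\alpha}$ such that the $D_{u_\alpha}F_\alpha$ are onto. For all $k\gg0$, there are monomials $\lambda_\alpha$ of degree $k-k_\alpha$ in the $t_i$, with no common zero, such that the differential of
\[F:H^0(X,\Lambda\otimes L^k)\to H^0(X,W\otimes L^{dk})\]
at $(\lambda_\alpha u_\alpha)$ is onto.
\end{lem}

\begin{proof}
Set $m_0=(m+2)(d-1)$, and index the blocks by the $\alpha\in\N^{m+1}$ with $|\alpha|=m_0$. Let $j=\lfloor(k-\max k_\alpha)/m_0\rfloor$. Define $\lambda_\alpha$ to be $t^{j\alpha}$ times a power of a variable occurring in $t^\alpha$, chosen to give the right degree. The exponent of this power is bounded independently of $k$.

The $A[t]$-module $\bigoplus_{i\geq0}H^0(W\otimes L^i)$ is finite. So $H^0(W\otimes L^{dk})$ is spanned by elements $t^\gamma w$ with $|\gamma|\geq dk-O(1)$. Then $|\gamma|/((d-1)j)\geq m_0+m+2-o(1)$. Rounding down the $m+1$ coordinates of $\gamma/((d-1)j)$ shows that some $\lambda_\alpha^{d-1}$ divides $t^\gamma$. The element $t^\gamma w/\lambda_\alpha^{d-1}$ lies in $H^0(W\otimes L^{k+(d-1)k_\alpha})$. By Serre vanishing, this group is the image of $H^0(\Lambda_\alpha\otimes L^k)$ under $D_{u_\alpha}F_\alpha$ for $k\gg0$.
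\end{proof}

\subsection{Existence of smooth zeros}

\begin{lem}
\label{RC}
Let $\Omega$ be algebraically closed. Over $\Omega(t)$, a sum of $d+1$ good blocks has a smooth zero.
\end{lem}

\begin{proof}
We may assume that $W\neq0$. Let $U$ be the smooth cone of smooth zeros of the sum. If $u$ and $u'$ are geometric smooth zeros of two different blocks, every nonzero linear combination of them lies in $U$. So the smooth zeros of all the blocks lie in a single geometric component $U^0$, which is therefore defined over $\Omega(t)$.

Choose geometric smooth zeros $u_0,\dots,u_d$ of the blocks. They define a rational curve $v=(x^\alpha y^{d-\alpha}u_\alpha)_\alpha$ in $\P(U^0)$. The pull-back of the tangent bundle is a quotient of the kernel of $D_vF:\Lambda\otimes\cO(d)\to W\otimes\cO(d^2)$. Every monomial of degree $d^2-2$ is divisible by some $(x^\alpha y^{d-\alpha})^{d-1}$. Hence $D_vF$ is onto on global sections after twisting by $\cO(-2)$, and $v$ is very free.

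A smooth compactification of $\P(U^0)$ is thus rationally connected. It has a rational point by \cite{GHS}, and its rational points are Zariski dense by \cite[IV.6.10]{Kollar}.
\end{proof}

\begin{prop}
\label{proj}
Let $X$ be a projective scheme of dimension $\leq m$ over an algebraically closed field $\Omega$, with a very ample line bundle $L$. The sum of enough good blocks on $X$ has a smooth zero after twisting by some power of $L$.
\end{prop}

\begin{proof}
We use induction on $m$. The case $m=0$ is Hensel's lemma.

We first show that the sum of enough blocks has a smooth zero over the residue field of any point $\eta\in X$. This is clear if $\eta$ is closed. Otherwise, a blow-up of $\overline{\{\eta\}}$ maps onto $\P^1$, with generic fiber $X'$ of dimension $<m$ over $\Omega(t)$. Pass to global sections on $X'$ after a large twist. By the induction hypothesis and Lemma \ref{frames}, we get $d+1$ good blocks over $\Omega(t)$. Lemma \ref{RC} gives a smooth zero of their sum. As the twisted target is globally generated, this is a smooth zero on $X'$, and in particular at $\eta$.

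We now prove, by descending induction on $e\geq-1$, that a twist of the sum of enough blocks has a zero which is smooth outside a closed subset of dimension $\leq e$. For $e=m$, take $0$. Assume the claim for some $e\geq 0$, and choose such zeros $u_\alpha\in H^0(\Lambda_\alpha\otimes L^{k_\alpha})$ in enough disjoint groups. Let $\cJ$ be the product of the annihilators of the cokernels of the $D_{u_\alpha}F_\alpha$. Its zero set $Z$ has dimension $\leq e$. Put $W'=\cJ^2W$ and
\[\Lambda'_\alpha=L^{-k_\alpha}\oplus\{w\in\cJ\Lambda_\alpha\mid D_{u_\alpha}F_\alpha(w)\in W'\otimes L^{(d-1)k_\alpha}\}.\]
Then $(y,w)\mapsto F_\alpha(yu_\alpha+w)$ is a system $\Lambda'_\alpha\to W'$, and $(1,0)$ is a smooth zero of it on all of $X$.

Take one more group, with sum $F'$. By the first paragraph and Hensel's lemma, $F'$ has a smooth zero modulo $\cJ^2$ at each generic point of $Z$. Clearing denominators gives a twisted global section $u'$ such that $F'(u')$ lies in the corresponding twist of $W'$, and $D_{u'}F'$ is onto at these generic points. Add the block $y'\mapsto F'(y'u')$, which has values in $W'$.

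Pass to global sections after a large twist. Lemma \ref{frames} gives a zero with $y'=0$ at which the differential in the variables of the $\Lambda'_\alpha$ is onto. The scheme of zeros is therefore smooth over the space of $y'$ at this point. So there is a zero for which $y'$ vanishes at no generic point of $Z$, and for which the map of sheaves $\bigoplus\Lambda'_\alpha\to W'$ given by the differential is still onto. Its image in the original blocks is a zero. It is smooth outside $Z$, where $W'=W$. It is also smooth at the generic points of $Z$, thanks to $y'u'$.
\end{proof}

\begin{cor}
\label{family}
Let $\pi:X\to H$ be a projective morphism of $\C$-schemes of finite type, with fibers of dimension $\leq m$. Let $L$ be relatively very ample, and consider enough good blocks on $X$. For all $k\gg0$, the system
\[\pi_*(\Lambda\otimes L^k)\to\pi_*(W\otimes L^{dk})\]
is good. A smooth zero of it over a field-valued point $h$ of $H$ gives a smooth zero of the twisted system on $X_h$.
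\end{cor}

\begin{proof}
For $k\gg0$, the direct images commute with restriction to all points of $H$, and the twisted sheaves are generated by their sections on all fibers (stratify $H$ so that the sheaves become flat). This proves the last assertion.

For the first, by noetherian induction, it suffices to treat a dense open subset of an integral subscheme of $H$, provided that this subset is independent of $k$. Apply Proposition \ref{proj} to enough groups on the geometric generic fiber. Spread out the resulting smooth zeros, together with sections $t_0,\dots,t_m$ of $L$ without common zero, over an affine variety dominating the subscheme. Lemma \ref{frames} over this variety concludes the proof.
\end{proof}

\section{Entire zeros}
\label{secentire}

\begin{prop}
\label{entire}
Consider enough blocks $F_j$ on $\C^N$, between free sheaves of finite rank and with entire coefficients. If each has a smooth zero at every point, their sum has an entire smooth zero.
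\end{prop}

We use Skoda's division theorem \cite{Skoda} in the following form. Let $\psi$ be plurisubharmonic on $\C^N$, and let $g=(g_1,\dots,g_b)$ be entire with $b>N$. If $f$ is entire and $I=\int|f|^2|g|^{-2(N+2)}e^{-\psi}$ is finite, then $f=\sum g_ih_i$ with $h_i$ entire and $\int|h|^2|g|^{-2(N+1)}e^{-\psi}\leq(N+1)I$.

\begin{proof}
The constants are chosen in the following order. The numbers $c_0,c_1,c_2$ below depend only on $N$ and $d$, and we fix $B$ large compared with them. Then $B$ determines $\tau$, $q$ and $b$ in Step 2, and hence the number of blocks. The constant $\kappa_0$ is chosen last, as large as needed.

\emph{Step 1: a weight.} By the implicit function theorem, there is a continuous increasing function $C(t)\geq2+t$ with the following properties. The norm of $F_j$ at $x$ is at most $C(|x|)$. On the ball of center $p$ and radius $1/C(|p|)$, there are holomorphic $u_{j,p}$ and $R_{j,p}$, bounded by $C(|p|)$, with
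\[F_j(u_{j,p})=0,\qquad D_{u_{j,p}}F_j\circ R_{j,p}=\mathrm{Id}.\]

Choose a smooth positive decreasing function $w$ on $[0,\infty)$ with $|w'|,|w''|\leq1$, so small that $k=w^{-100}$ satisfies $k(t)\geq\kappa_0C(\sqrt t+1)^{100}$. A double primitive of a very small positive function will do. Set
\[\kappa(x)=k(|x|^2),\qquad\Phi(x)=\int_0^{|x|^2}k(t)\,dt.\]
The real Hessian of $\Phi$ is at least $2\kappa$. The derivatives of $\Phi$ of orders $1$ to $3$, and those of $\kappa$ of orders $1$ and $2$, are at most $\kappa^{9/8}$. Let $|\cdot|_x$ be the norm defined by the Hessian at $x$, and let $U_x$ be the Euclidean ball of center $x$ and radius $\kappa(x)^{-1/4}$. On $U_x$, both $\kappa$ and the Hessian norm are constant up to a factor that tends to $1$ as $\kappa_0\to\infty$. Moreover, for $\beta$ in any fixed bounded range, $\Phi-\beta\log\kappa$ is convex.

We say that $f$ has \emph{type} $(a,\beta)$ if $|f|\leq e^{a\Phi}\kappa^{-\beta}$.

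\emph{Step 2: peak functions.} Put $\rho=(\log\kappa)^{1/2}$. Let $\Pi\subset\C^N$ be a maximal set for which the ellipsoids $\{|x-p|_p<\rho(p)\}$, $p\in\Pi$, are disjoint. Every $x$ satisfies $|x-p|_p\leq3\rho(p)$ for some $p\in\Pi$. By comparing volumes, $U_x$ contains at most $\kappa(x)^N$ points of $\Pi$.

Given $\tau\geq3$, say that $p$ is \emph{near} $x$ if $|x-p|_p\leq\tau\rho(p)$. Comparing volumes again, a given $p$ shares a near point with only boundedly many others. So $\Pi$ can be coloured with $b>N$ colours, where $b$ depends only on $\tau$ and $N$, in such a way that at most one point of each colour is near any given $x$.

Let $\sigma_p$ be the exponential of a complex affine function whose real part is tangent to $\Phi$ at $p$. Write $|\sigma_p|=e^{\Phi-D_p}$. Taylor's formula with integral remainder gives
\begin{align*}
\tfrac13|x-p|_p^2\leq D_p(x)&\leq|x-p|_p^2&&\text{if }p\in U_x,\\
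D_p(x)&\geq c\,\big(\kappa(x)^{1/2}+\kappa(p)^{1/2}+|x-p|\big)&&\text{if }p\notin U_x,
\end{align*}
with $c>0$ absolute. For the second line, keep only the contributions of the two ends of the segment $[p,x]$.

Let $(f_p)$ be holomorphic and bounded by $C(|p|)$ on the balls of Step 1. Let $T_qf_p$ be the Taylor polynomial of order $q$ at $p$. For a colour $i$, set $\Sigma_i(f)=\sum\sigma_pT_qf_p$, the sum being over the points of colour $i$. We claim that, if $\tau$ and $q$ are large in terms of $B$, this series is entire and
\begin{equation}
\label{peak}
|\Sigma_i(f)(x)-\sigma_p(x)f_p(x)|\leq e^{\Phi(x)}\kappa(x)^{-B}.
\end{equation}
Here $p$ is the point of colour $i$ near $x$, and the term $\sigma_pf_p$ is omitted if there is none. Indeed, after dividing by $e^\Phi$, the Taylor error at the near point is at most $\kappa^{1-q/5}$. The other points of $U_x$ contribute at most $\kappa^{N+1-\tau^2/4}$. The points outside $U_x$ contribute $O(e^{-c\kappa(x)^{1/2}})$, because $|T_qf_p(x)|\leq\kappa(p)^{q+2}(1+|x-p|)^q$.

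Put $s_i=\Sigma_i(1)$. By \eqref{peak},
\begin{equation}
\label{size}
e^\Phi\kappa^{-10}\leq\max_i|s_i|\leq2e^\Phi.
\end{equation}

\emph{Step 3: division.} Let $e\in\{d-1,d\}$, let $a>(N+2)e$ be an integer, and let $f$ be entire of type $(a,\beta)$. Apply Skoda's theorem to $g=(s_i^e)$ and
\[\psi=2(a-(N+2)e)\Phi-2\beta'\log\kappa,\qquad\beta'=\beta-10d(N+2)-N-1.\]
By \eqref{size}, the integrand of $I$ is at most $\kappa^{-2N-2}$. The mean value inequality on balls of radius $\kappa^{-2}$ turns the resulting $L^2$ estimate into a pointwise one. We obtain $f=\sum s_i^eh_i$ with $h_i$ of type $(a-e,\beta-c_0)$.

Now set $m_0=(N+2)d$ and $a=d(m_0+1)$. Divide once with $e=d$, and then $m_0$ times with $e=d-1$. This shows that every entire $f$ of type $(a,\beta)$ can be written as
\begin{equation}
\label{div}
f=\sum_{i}\sum_{|\gamma|=m_0}s_i^d\,s^{(d-1)\gamma}z_{i\gamma},\qquad z_{i\gamma}\text{ entire of type }(m_0,\beta-c_2),
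\end{equation}
where $\gamma\in\N^b$.

\emph{Step 4: Newton's method.} Use one block for each pair $j=(i,\gamma)$. Put $P_j=\Sigma_i(u_{j,\cdot})$ and $Q_j=\Sigma_i(R_{j,\cdot})$. By \eqref{peak}, both $F_j(P_j)$ and $D_{P_j}F_j\circ Q_j-s_i^d\,\mathrm{Id}$ have type $(d,B-2d-2)$. Define $G$ and $E$ by
\[G(z)=\sum_jF_j(s^\gamma P_j+Q_jz_j)=G(0)+\sum_js_i^d\,s^{(d-1)\gamma}z_j+E(z).\]
Then $G(0)$ has type $(a,B-c_1)$. If $z$ and $z'$ have type $(m_0,B/2)$, then pointwise
\begin{equation}
\label{lip}
|E(z)-E(z')|\leq e^{(a-m_0)\Phi}\kappa^{c_1-B/2}|z-z'|.
\end{equation}

Start from $z^0=0$, and obtain $z^{\nu+1}$ by subtracting from $z^\nu$ a solution of \eqref{div} for $f=G(z^\nu)$. Then $G(z^{\nu+1})=E(z^{\nu+1})-E(z^\nu)$. Assume that $B/2>c_1+c_2+10a+1$. By induction, $2^\nu G(z^\nu)$ has type $(a,B-c_1)$ and $z^\nu$ has type $(m_0,B/2)$. The $z^\nu$ converge locally uniformly to a zero $z$ of $G$.

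At a given point, choose $i$ with $|s_i|$ maximal, and let $\gamma$ be $m_0$ times the $i$-th basis vector. By \eqref{size} and \eqref{lip}, the derivative of $G$ with respect to $z_{i\gamma}$ is invertible. So the zero that we have constructed is smooth.
\end{proof}

\section{Meromorphic zeros}
\label{secmero}

\subsection{Stein algebras}
\label{parStein}

Let $S\subset\C^N$ be a reduced irreducible closed analytic subset of dimension $n$, and put $R=\cO(S)$. We use the following standard facts; see \cite[\S 1]{Comp} and \cite{Bingener}.

For $s\in S$, the local ring $R_s$ is noetherian of dimension $n$, and $R_s\to\cO_{S,s}$ is faithfully flat. The primes of $R_s$ are the ideals $\kp_Z$ of the irreducible analytic subsets $Z$ through $s$, and the residue field of $\kp_Z$ is $\cM(Z)$. An inclusion between coherent subsheaves of a coherent sheaf holds at a general point of $Z$ if and only if it holds for their global sections localized at $\kp_Z$.

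By Cartan's theorems, a global section of the ideal sheaf generated by finitely many functions lies in the ideal of $R$ that they generate. By Baire's theorem, a coherent ideal has a global section that vanishes nowhere on a given countable set disjoint from its zero set. In particular, it has $n+1$ sections with the same zero set as itself.

Finally, consider a point of $\P^q$ with values in a finite extension of $\cM(S)$. Its Zariski closure in $\P^q\times\Spec R$ and the closure of its graph in $\P^q\times S$ have the same complex points over each $s\in S$. Such a point is a specialization of a point of the first lying over $\kp_Z$ if and only if it lies on an irreducible analytic subset of the second with image $Z$. This follows from relative GAGA and from the flatness of $R\to\cO_{S,s}$. In particular, $\varphi\in Y(\cM(S))$ is tame if and only if every valuation ring of $\cM(S)$ dominating some $R_s$ has a center on $Y$.

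\subsection{Patching along a divisor}

\begin{prop}
\label{patch}
Let $\delta\in R$ be nonzero, with zero set $\Delta$. Consider enough blocks between free $R$-modules of finite rank, with target $R^r$. Assume that each block has a smooth zero at every point of $S\setminus\Delta$, and a smooth zero over $\widehat{R_{\kp_Z}}[1/\delta]$ for every irreducible analytic subset $Z\subset\Delta$. Then their sum has a smooth zero over $\cM(S)$.
\end{prop}

We may assume that $r>0$. Let $u$ be a vector in the sum $F$ of a group of blocks. We write $J(u)$ for the ideal of $r\times r$ minors of $D_uF$. For $\mu\in J(u)$, there is a matrix $R_\mu$ with $D_uF\circ R_\mu=\mu\,\mathrm{Id}$. We say that a vector lies in an ideal if all its coordinates do.

A \emph{chart} is a pair $(\lambda,u)$, with entries in $R$, such that
\begin{equation}
\label{chart}
\delta\in\sqrt{J(u)}\quad\text{and}\quad F(u)\in\delta J(u)^2
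\end{equation}
hold in $\cO_{S,s}$ for every $s$ in $\Delta_\lambda=\Delta\cap\{\lambda\neq0\}$. An \emph{atlas} is a finite family of charts that use disjoint groups of blocks. Its \emph{gap} is the set of points of $\Delta$ that lie in no $\Delta_\lambda$. Consider the statement
\begin{itemize}
\item[$(A_k)$] with enough blocks, there is an atlas whose gap has dimension $\leq k$.
\end{itemize}
The empty atlas proves $(A_{n-1})$.

\begin{lem}
\label{normal}
Assume $(A_k)$, and fix a number of atlases. With enough blocks, we can find that many atlases, using disjoint blocks and with gaps of dimension $\leq k$, and a finitely generated ideal $\cJ\subset\delta R$ with zero set $\Delta$, such that all their charts satisfy
\begin{equation}
\label{norm}
F(u)\in\cJ^4,\qquad\lambda\cJ\subset J(u).
\end{equation}
\end{lem}

\begin{proof}
Start with $n$ atlases for each one required. For each of their charts, consider the annihilator of the $\delta$-power torsion of $\cO_S/J(u)$. It is a coherent ideal, with zero set inside $\Delta$, and it equals $J(u)$ along $\Delta_\lambda$. Let $\cJ$ be a finitely generated subideal, with zero set $\Delta$, of $\delta$ times the product of these annihilators.

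Fix a chart $(\lambda,u)$ and a countable set $\Xi\subset\Delta_\lambda$. We construct a chart $(\lambda',u')$ satisfying \eqref{norm}, with $\Xi\subset\Delta_{\lambda'}$. All the functions $\lambda_i$ below are chosen to vanish nowhere on $\Xi$. Let $\mu_a$ be generators of $J(u)$. There is $\lambda_1$ with $\lambda_1F(u)=\delta\sum\mu_a\mu_be_{ab}$, for some $e_{ab}\in R^r$. For $w=\delta\sum\mu_aR_{\mu_b}z_{ab}$, we have
\[F(u+w)=\delta\sum\mu_a\mu_b\big(e_{ab}/\lambda_1+z_{ab}+\delta Q_{ab}(z)\big),\]
where $Q$ is a polynomial with coefficients in $R$. Since $\delta$ is locally nilpotent modulo $\cJ^4$, the equation $e/\lambda_1+z+\delta Q(z)=0$ has a unique solution with coordinates in the sheaf $(\cO_S/\cJ^4)[1/\lambda_1]$. Its ideal of denominators is coherent and has no zero on $\Xi$. So the solution can be represented as $z'/\lambda_2$, with $z'$ having coordinates in $R$.

At the points of $\Xi$, we now have $F(u+w)\in\cJ^4$. There we also have $J(u+w)=J(u)\supset\cJ$, by Nakayama's lemma. Hence $u'=\lambda_3\lambda_2(u+w)$ satisfies $F(u')\in\cJ^4$ for a suitable $\lambda_3$. Take for $\lambda'$ a section of $(J(u'):\cJ)$ that vanishes nowhere on $\Xi$. Note that \eqref{norm} implies \eqref{chart} along $\Delta_{\lambda'}$.

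Now take $n$ of the original atlases, and let $Z$ be the union of their gaps. Modify them one after the other. At each step, choose the sets $\Xi$ so as to cover a point of each component of the still uncovered part of $\Delta$ that is not contained in $Z$. After $n$ steps, the uncovered part lies in $Z$.
\end{proof}

\begin{lem}
\label{step}
For $k\geq0$, the statement $(A_k)$ implies $(A_{k-1})$.
\end{lem}

\begin{proof}
Take two atlases as in Lemma \ref{normal}, and one more block. Let $(Z_a)$ be the $k$-dimensional components of the gap of the second atlas. Using the first atlas $(\lambda_i,u_i)$ and the extra block, we shall construct a vector $u$ that satisfies \eqref{chart} in each $R_{\kp_{Z_a}}$. Then $(\lambda,u)$ is a chart for some $\lambda$ that vanishes identically on no $Z_a$. Adding it to the second atlas proves $(A_{k-1})$.

Fix $a$, and let $(A,\km)$ be the completion of $R_{\kp_{Z_a}}$. The gap of the first atlas has dimension $\leq k$, so $\delta$ and the $\lambda_i$ generate an ideal of $A$ containing a power of $\km$. By hypothesis, and after multiplying by a power of $\delta$, the extra block has a zero $\hat u\in\cJ^3A$ with $\delta^c\in J(\hat u)$ for some $c\geq 1$.

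Over $A[1/\lambda_i]$, the image of $D_{u_i}F$ contains the vectors lying in $\cJ$. By \eqref{norm}, we can run Newton's method with the fixed differential $D_{u_i}F$: an error in $\cJ^j$, with $j\geq4$, is corrected by a vector in $\cJ^{j-1}$, leaving an error in $\cJ^{j+2}$. Stop after finitely many steps and clear denominators. This gives an integer $\nu$ and vectors $w_i\in\cJ^3A$ with
\[F(\lambda_i^\nu u_i+w_i)\in\delta^{2c+1}A.\]

Let $K$ be a large integer. Choose $y_i\equiv\lambda_i^\nu$ modulo $\km^K$, and choose $w_i'\equiv w_i$ and $u'\equiv\hat u$ modulo $\km^K\cJ^3$. Put $u=((y_iu_i+w'_i)_i,u')$ and $J=J(u)$. We claim that $u$ satisfies \eqref{chart} in $A$ if $K$ is large enough. Since $F(u_i)$, $w_i$ and $\hat u$ lie in $\cJ^3$, we have
\begin{equation}
\label{errors}
F(u)\in\delta^{2c+1}A+\km^K\cJ^3,\qquad\delta^c\in J+\km^K\cJ.
\end{equation}
Set $e=r(d-1)$. The minors of the $i$-th group give $y_i^eJ(u_i)\subset J+\cJ^3$, and hence $y_i^e\lambda_i\cJ\subset J+\delta\cJ$. For large $K$, the ideal generated by $\delta$ and the $y_i^e\lambda_i$ contains a power $\km^{\nu'}$ that does not depend on $K$. So the module $P=(\cJ A+J)/J$ satisfies $\km^{\nu'}P\subset\delta P$. Together with \eqref{errors}, this gives
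\[\km^{c\nu'}P\subset\delta^cP\subset\km^KP.\]
If $K>2c\nu'$, Nakayama's lemma yields $\km^{c\nu'}\cJ\subset J$. Then \eqref{errors} shows that $\delta^c\in J$ and $F(u)\in\delta J^2$. This proves the claim.

It remains to realize these congruences globally, for all $a$ at once. By homogeneity, we may allow a common factor $g\in R$ lying in no $\kp_{Z_a}$. The data are classes $x_a/g_a$ modulo $\kp_{Z_a}^{K_a}$, where $g_a\notin\kp_{Z_a}$ and the $x_a$ are global sections of one coherent sheaf $\mathcal G$, a direct sum of copies of $\cO_S$ and $\cJ^3\cO_S$. The family $(Z_a)$ is locally finite, so the sheaf $\prod_a\mathcal G/\mathcal I_{Z_a}^{K_a}\mathcal G$ is coherent. Consider the ideal of those $g$ for which $(gx_a)_a$ lies in the image of the map $x\mapsto(g_ax)_a$ from $\mathcal G$ to this product. It is coherent, and it is the unit ideal at a general point of each $Z_a$. So it has a global section $g$ lying in no $\kp_{Z_a}$. Theorem B provides the corresponding global section $x$.
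\end{proof}

\begin{proof}[Proof of Proposition \ref{patch}]
By Lemmas \ref{step} and \ref{normal}, we have enough atlases with empty gap that satisfy \eqref{norm} for one ideal $\cJ=(\mu_1,\dots,\mu_p)$. Put $W=(R^r)^{p^2}$, and define $\mu:W\to R^r$ by $\mu(z)=\sum\mu_a\mu_bz_{ab}$. From one such atlas and one further block $F'$, we build a block with target $W$ that has a smooth zero at every point of $S$. It is the sum of the following systems.

For each chart $(\lambda,u)$, set $\rho(z)=\sum\mu_aR_{\lambda\mu_b}z_{ab}$ for $z\in W$. By \eqref{norm}, we can write
\[F(yu+\rho(z))=\mu\big(y^de+\lambda y^{d-1}z+Q(y,z)\big),\]
where $e\in\cJ W$, and $Q$ is homogeneous of degree $d$ and of order $\geq2$ in $z$. We take the system in parentheses. Along $\Delta_\lambda$, it has the smooth zero $(1,0)$.

We also write $F'(\sum\mu_av_a)=\mu(\widetilde F(v))$, and take the system $\widetilde F(v)+y^{d-1}\theta(z')$. Here $\theta$ is the linear map given by the Koszul relations among the $\mu_a\mu_b$, so its image is $\ker\mu$ outside $\Delta$. This system has a smooth zero at every point of $S\setminus\Delta$, because $F'$ does.

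Extend the coefficients of each new block to $\C^N$. Add to it a term $y_0^{d-1}\sum h_iz_i$ in new variables, where the $z_i$ are vectors in the target and the $h_i$ are finitely many entire functions whose common zero set is $S$. The blocks now have smooth zeros at all points of $\C^N$. Proposition \ref{entire} gives an entire smooth zero of their sum. Restrict it to $S$. Composed with $\mu$, the restricted sum is the original sum evaluated at a linear function of the new variables. Since $\mu$ is onto over $\cM(S)$, we obtain a smooth zero of the original sum over $\cM(S)$.
\end{proof}

\subsection{The Tsen--Lang principle}

\begin{thm}
\label{thTL}
Let $S\subset\C^N$ be an irreducible closed analytic subset. Let $Y$ be a quasi-projective $\C$-scheme, and let $\varphi\in Y(\cM(S))$ be tame. The sum of enough good blocks on $Y$ has a smooth zero over $\varphi$. The number of blocks required depends only on $N$ and $d$.
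\end{thm}

\begin{proof}
We use induction on $n=\dim S$, the case $n=0$ being trivial. Let $L=\cO(1)$ on $\overline Y$. Choose $\delta\neq0$ such that $\varphi$ extends to a morphism $\Spec R[1/\delta]\to Y$ along which $L$, $W$ and the $\Lambda_j$ become free. After multiplying by a power of $\delta$, the blocks have coefficients in $R$. They have smooth zeros at all points outside $\Delta=\{\delta=0\}$.

Let $Z\subset\Delta$ be irreducible, and put $A=R_{\kp_Z}$. By Proposition \ref{patch}, it suffices to show that the sum of enough blocks has a smooth zero over $\widehat A[1/\delta]$, with a number of blocks that does not depend on $Z$.

Let $X$ be the closure of $\varphi$ in $\overline Y\times\Spec A$. Its closed fiber $E$ is a projective scheme of dimension $\leq n$ over $\cM(Z)$. It defines a point $h$ of a Hilbert scheme $\overline H$ of $\overline Y$, with a fixed Hilbert polynomial. Let $H\subset\overline H$ be the open subscheme parametrizing the subschemes contained in $Y$.

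We claim that $h$ is a tame point of $H$. Let $V$ be a valuation ring of $\cM(Z)$ dominating $\cO(Z)_s$, for some $s\in Z$. The extension of $h$ to $V$ corresponds to the closure of $E$ in $\overline Y_V$. This closure maps into the Zariski closure of $\varphi$ in $\overline Y\times\Spec R$. Its closed fiber lies over $s$, so it is contained in $Y$, because $\varphi$ is tame. Thus $V$ has a center on $H$, which proves the claim. In particular, $E$ lies over $Y$, and hence so does $X$.

Apply Corollary \ref{family} to the universal family over $H$. For $k\gg0$, it gives enough good blocks on $H$. The induction hypothesis applies to $Z$ and $h$. We deduce that enough disjoint groups $\alpha$ have smooth zeros in $H^0(E,\Lambda_\alpha\otimes L^k)$. If $k$ is large, these lift to sections $u_\alpha$ on $X_{\widehat A}$. By properness, the differentials at the $u_\alpha$ are onto on all of $X_{\widehat A}$.

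Choose $n+1$ sections of $L$ with no common zero on $E$, and hence none on $X_{\widehat A}$. For $k'\gg0$, Lemma \ref{frames} gives $v=(\lambda_\alpha u_\alpha)$ at which the differential on global sections is onto. Moreover, if $\km$ is the maximal ideal of $\widehat A$, then
\[F(v)\in H^0(X_{\widehat A},\km W\otimes L^{dk'})=\km H^0(X_{\widehat A},W\otimes L^{dk'}).\]
By Hensel's lemma, $v$ is congruent modulo $\km$ to an exact zero. This zero is smooth along $E$, hence on $X_{\widehat A}$. Since $X\to\Spec A$ is an isomorphism where $\delta$ is invertible, it restricts to a smooth zero over $\widehat A[1/\delta]$.
\end{proof}

\section{Vanishing of long symbols}

Fix a prime $\ell$. Symbols are taken in Milnor $K$-theory modulo $\ell$. Our fields contain $\C$, so that $\{a,a\}=\{a,-1\}=0$. The \emph{$\ell$-rank} of a valuation with value group $\Gamma$ is the dimension of $\Gamma/\ell\Gamma$.

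\subsection{Kummer coverings}

Let $S\subset\C^N$ and $R$ be as in \S\ref{parStein}. Let $a_1,\dots,a_m\in R$ be independent modulo $\ell$-th powers in $\cM(S)^*$. Put $\delta=\prod a_j$ and $\Delta=\{\delta=0\}$. Let $T\to S$ be the normalization of $S$ in $\cM(S)(a_1^{1/\ell},\dots,a_m^{1/\ell})$. We identify the characters of its Galois group with $(\Z/\ell)^m$. The eigenfunctions of character $\chi$ are the $\cM(S)$-multiples of $a^{\chi/\ell}$, the exponents being taken in $[0,\ell)$.

An \emph{eigenfamily} is a finite family $y=(y_i)$ of nonzero holomorphic eigenfunctions on $T$, with characters $\chi_i$. Let $X(y)\subset S\times\P^q$ be the closure of the graph of the map that $y$ defines. For $x\in X(y)$, let $\Theta_y(x)\subset(\Z/\ell)^m$ be the subgroup generated by the $\chi_i-\chi_j$, where $i$ and $j$ index homogeneous coordinates that do not vanish at $x$. Replacing $y$ by its pairwise products with another eigenfamily can only enlarge these subgroups.

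\begin{prop}
\label{Kummer}
Assume that all valuations on the fields $\cM(Z)$, for $Z\subsetneq S$ irreducible, have $\ell$-rank $\leq c$. Then there is an eigenfamily $y$ such that $\Theta_y(x)$ has index $\leq\ell^{c+n}$ for all $x\in X(y)$.
\end{prop}

\begin{proof}
Call $x$ \emph{bad} if the index is greater than $\ell^{c+n}$. The bad points form a closed analytic subset. By descending induction on $k$, we construct $y$ such that:
\begin{itemize}
\item[$(B_k)$] all bad points lie over $\Delta$, and no bad point lies on an irreducible analytic subset of $X(y)$ whose image is contained in $\Delta$ and has dimension $>k$.
\end{itemize}
The family $(1,a_1^{1/\ell},\dots,a_m^{1/\ell})$ satisfies $(B_{n-1})$, and $(B_{-1})$ is the proposition. Assume that $y$ satisfies $(B_k)$. Consider the components of $X(y)\cap\{\delta=0\}$ that contain a bad point. Let $(Z_a)$ be the locally finite family of those of their images that have dimension $k$.

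\emph{Step 1: one component.} Fix $Z=Z_a$, and put $\kp=\kp_Z$ and $A=R_\kp$. Choose $h_1,\dots,h_p\in R$ with zero set $Z$ that generate $\kp A$. We construct an eigenfamily $y_a$, with common zeros only over $Z$, such that no irreducible analytic subset of $X(y\cdot y_a)$ with image $Z$ contains a bad point.

Let $X_A$ be the Zariski closure of the point defined by $y$ in $\P^q_A$. Call a component of $X_A\cap\{\delta=0\}$ \emph{horizontal} if it is not contained in the closed fiber. As $X_A$ is noetherian, there is an integer $\nu$ such that $\delta$ divides all the $h_i^\nu$ at every point outside the horizontal components.

Let $\mathcal V$ be the set of valuation rings $V$ of $\cM(T)$ such that
\[R\subset V,\qquad\kp A\subset\km_V,\qquad h_i^{\nu+1}\in\delta V\text{ for all }i.\]
It is compact for the constructible topology. Fix $V\in\mathcal V$, with valuation $v$. The ring $V[1/\delta]$ contains $A$, and its center is a prime $\kq\subset\kp$ with $\delta\notin\kq$. So $v$ induces a valuation $\bar v$ on the fraction field of $A/\kq$. A coarsening of $\bar v$ dominates $A/\kq$. By Abhyankar's inequality \cite{Abh}, the rational rank of this coarsening and the transcendence degree of its residue field over $\cM(Z)$ add up to at most $n$. The residual valuation has $\ell$-rank $\leq c$ on $\cM(Z)$. Hence $\bar v$ has $\ell$-rank $\leq c+n$.

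It follows that the characters $\chi$ for which $\bar v(a^\chi)$ is divisible by $\ell$ form a subgroup of index $\leq\ell^{c+n}$. For each of them, there are $f,g\in R\setminus\kq$ with $v(f)=v(ga^{\chi/\ell})$. Since $f\notin\kq$, this value is bounded by a multiple of $v(\delta)$. So for some $\nu'$,
\[v(f)=v(ga^{\chi/\ell})\leq v(h_i^{\nu'})\quad\text{for all }i.\]
These finitely many conditions define a neighborhood of $V$ in $\mathcal V$. Cover $\mathcal V$ by finitely many such neighborhoods. Let $y_a$ be the product of all the families $(f,ga^{\chi/\ell},h_1^{\nu'},\dots,h_p^{\nu'})$ that occur. By construction, a point of $X(y\cdot y_a)$ that is the center of some $V\in\mathcal V$ is not bad.

Now let $x$ lie on an irreducible analytic subset of $X(y\cdot y_a)$ with image $Z$. By \S\ref{parStein}, it is the center of a valuation ring $V\supset R$ that has a coarsening $V'$ dominating $A$. In particular, $\kp A\subset\km_{V'}\subset\km_V$. There are two cases.
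\begin{itemize}
\item The center of $V'$ on $X_A$ lies on no horizontal component. Then $h_i^{\nu+1}\in\delta\km_{V'}\subset\delta V$ for all $i$. So $V\in\mathcal V$, and $x$ is not bad.
\item The center of $V'$ lies on a horizontal component. Then the image of $x$ in $X(y)$ lies on an irreducible analytic subset whose image is contained in $\Delta$ and strictly contains $Z$. It is not bad by $(B_k)$, so $x$ is not bad either.
\end{itemize}

\emph{Step 2: all components.} Let $\mathfrak b\subset\cO_T$ be the product of the ideals generated by $y$ and by all the $y_a$. This product is locally finite, so $\mathfrak b$ is coherent. It is also Galois-stable. Let $X'\to T$ be its blow-up. For each $\chi$, use Baire's theorem to choose $n+1$ elements of the $\chi$-eigenspace of $H^0(T,\mathfrak b)$ that have, as sections of $\mathfrak b\cO_{X'}$, the same common zeros as the whole eigenspace. Let $y'$ be the family of the nonzero functions so chosen.

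The space $X'$ maps properly onto $X(y')$, onto $X(y)$, and onto each $X(y\cdot y_a)$. At a point of $X'$, the group $\Theta_{y'}$ contains $\Theta_y$ and each $\Theta_{y\cdot y_a}$. To see this, multiply by an eigensection of the product of the remaining ideals that generates it at this point; such a section exists by Theorem A.

Take an irreducible analytic subset of $X(y')$ whose image lies in $\Delta$ and has dimension $\geq k$, and lift it to $X'$. If its image is some $Z_a$, it contains no bad point by Step 1. Otherwise, it contains none by $(B_k)$ and the definition of the $Z_a$. So $y'$ satisfies $(B_{k-1})$.
\end{proof}

\subsection{Moving a symbol}

\begin{lem}
\label{neutral}
Let $a_1,\dots,a_s$ be nonzero elements of a field containing $\C$. If $f=\sum_{I\subset\{1,\dots,s\}}a^Ix_I^\ell$ is nonzero, where $a^I=\prod_{i\in I}a_i$, then $\{f,a_1,\dots,a_s\}=0$.
\end{lem}

\begin{proof}
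The case $s=0$ is clear. Write $f=f_0+a_1f_1$, where $f_0$ and $f_1$ are sums of the same kind for $a_2,\dots,a_s$. By induction, those $f_i$ that are nonzero annihilate $\alpha=\{a_2,\dots,a_s\}$. The conclusion follows at once if $f_0f_1=0$. Otherwise, put $u=a_1f_1/f_0$. Then $\{a_1\}\alpha=\{u\}\alpha$ and $f=f_0(1+u)$. Hence $\{f,a_1\}\alpha=\{1+u,u\}\alpha=0$.
\end{proof}

\begin{prop}
\label{move}
Under the hypothesis of Proposition \ref{Kummer}, there are $b_1,\dots,b_m$ in $\cM(S)^*$ with $\{a_1,\dots,a_m\}=\{b_1,\dots,b_m\}$ and the following property. At every point of the closure of the graph of $(b_1:\dots:b_m)$ in $S\times\P^{m-1}$, at most $\ell^{c+n}+n$ homogeneous coordinates vanish.
\end{prop}

\begin{proof}
Let $y$ be given by Proposition \ref{Kummer}, and put $X=X(y)$ and $\Theta=\Theta_y$. Let $V_\chi$ be the span of the monomials in $y$ of degree $\ell^m$ and character $\chi$. We view them as sections of $\cO(\ell^m)$ on $X$. If $\chi\in\Theta(x)$, some element of $V_\chi$ does not vanish at $x$. Indeed, $\chi$ is a sum of at most $\ell^m$ differences of characters of coordinates that do not vanish at $x$. These differences may be taken relative to one fixed such coordinate, whose $\ell^m$-th power is invariant.

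Let $e_j$ be the character of $a_j^{1/\ell}$, and write $e_I=\sum_{i\in I}e_i$. Define
\[b_j=\sum_{I\subset\{j+1,\dots,m\}}y_{j,I}^\ell,\qquad y_{j,I}\in V_{e_j+e_I}.\]
Each $y_{j,I}^\ell$ is $a_ja^I$ times an $\ell$-th power in $\cM(S)$. If the $b_j$ are nonzero, Lemma \ref{neutral} allows us to replace $a_1$ by $b_1$, then $a_2$ by $b_2$, and so on, without changing the symbol.

Say that $j$ is \emph{available} at $x$ if $e_j+e_I\in\Theta(x)$ for some $I\subset\{j+1,\dots,m\}$. This is a Zariski open condition on $x$, and it holds at a general point. Let $\Sigma_j$ be the set of classes modulo $\Theta(x)$ of the $e_I$, for $I\subset\{j+1,\dots,m\}$. If $\Sigma_{j-1}=\Sigma_j$, then $\Sigma_j$ is stable under adding $e_j$. It then contains $-e_j$, so $j$ is available. Hence fewer than $\ell^{c+n}$ indices are unavailable at $x$.

If $j$ is available at $x$, a general choice of the $y_{j,I}$ gives $b_j(x)\neq0$. For a set $J$ of indices, let $X_J$ be the locus where every $j\in J$ is available and satisfies $b_j=0$. Choose the $b_j$ one after the other. Each time, avoid countably many proper algebraic subsets of the parameter space, so that $b_j$ is nonzero and vanishes identically on no component of an earlier $X_J$ on which $j$ is generically available. Then $\dim X_J\leq n-|J|$ for all $J$.

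So at each point of $X$, at most $n$ of the available $b_j$ vanish, and at most $\ell^{c+n}+n$ of the $b_j$ vanish in all. If $m>\ell^{c+n}+n$, the $b_j$ define a holomorphic map on $X$, and the closure of the graph is the image of $X$. Otherwise, there is nothing to prove about the graph.
\end{proof}

\subsection{The cohomological dimension}

\begin{thm}
\label{thcd}
For every $n$ and every prime $\ell$, there is an integer $c(n,\ell)$ such that, for all reduced irreducible Stein spaces $S$ of dimension $\leq n$, one has $K^M_m(\cM(S))/\ell=0$ for $m>c(n,\ell)$, and $\cd_\ell\cM(S)\leq c(n,\ell)$.
\end{thm}

\begin{proof}
We prove the first assertion by induction on $n$, starting from $c(0,\ell)=0$. Put $c=c(n-1,\ell)$. A valuation with value group $\Gamma$ induces a surjection from Milnor $K$-theory modulo $\ell$ onto the exterior algebra of $\Gamma/\ell\Gamma$. So all valuations on the fields $\cM(Z)$ with $\dim Z<n$ have $\ell$-rank $\leq c$.

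Let $S$ have dimension $n$. By \cite[Theorem 5]{Nar}, there is a proper injective holomorphic map $S\to\C^{2n+1}$. Replacing $S$ by its image does not change $\cM(S)$. Let $M$ be the number of blocks required in Theorem \ref{thTL} for $N=2n+1$ and $d=\ell$. Put
\[e=\ell^{c+n}+n,\qquad m=M(e+2).\]
We show that every symbol $\{a_1,\dots,a_m\}$ vanishes. Multiplying by $\ell$-th powers, we may assume that the $a_j$ are holomorphic. We may also assume that they are independent modulo $\ell$-th powers, as the symbol is zero otherwise. Let $b_1,\dots,b_m$ be given by Proposition \ref{move}.

Let $Y\subset\P^{m-1}$ be the open subset where at most $e$ of the homogeneous coordinates $t_j$ vanish. Then $\varphi=(b_1:\dots:b_m)$ is a tame point of $Y(\cM(S))$. Divide the indices into $M$ sets $J$ of size $e+2$, and consider the blocks
\[\cO_Y^{J}\to\cO_Y(1),\qquad(x_j)\mapsto\sum_{j\in J}t_jx_j^\ell.\]
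At each point of $Y$, each block has at least two nonzero coefficients, so the blocks are good. By Theorem \ref{thTL}, there are $x_j\in\cM(S)$, not all zero, with $\sum b_jx_j^\ell=0$. A symbol whose entries add up to zero vanishes \cite[Lemma 1.3]{Milnor}. Apply this to the nonzero terms $b_jx_j^\ell$. We get $\{b_1,\dots,b_m\}=0$, and hence $\{a_1,\dots,a_m\}=0$. So we may take $c(n,\ell)=m-1$.

Every finite extension of $\cM(S)$ is the field of meromorphic functions on an irreducible Stein space $S'$ of the same dimension \cite[\S 1.5]{Comp}. By the norm residue theorem \cite{Voe},
\[H^m(\cM(S'),\Z/\ell)\simeq K_m^M(\cM(S'))/\ell=0.\]
Passing to the fixed field of a Sylow pro-$\ell$ subgroup of the absolute Galois group, we conclude from \cite[I.3.3 and I.4.1]{Serre} that $\cd_\ell\cM(S)\leq m-1$.
\end{proof}

\begin{thebibliography}{Ben26}

\bibitem[Abh56]{Abh} S.~Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. \textbf{78} (1956), 321--348.

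\bibitem[Ben23]{Comp} O.~Benoist, \emph{\'Etale cohomology of algebraic varieties over Stein compacta}, arXiv:2305.06054.

\bibitem[Ben24a]{Artin} O.~Benoist, \emph{On the Artin vanishing theorem for Stein spaces}, arXiv:2410.04291.

\bibitem[Ben24b]{Surf} O.~Benoist, \emph{On the field of meromorphic functions on a Stein surface}, arXiv:2410.16809.

\bibitem[Ben26]{Alg} O.~Benoist, \emph{\'Etale cohomology of Stein algebras}, arXiv:2604.05625.

\bibitem[Bin76]{Bingener} J.~Bingener, \emph{Schemata \"uber Steinschen Algebren}, Schr. Math. Inst. Univ. M\"unster (2) \textbf{10}, 1976.

\bibitem[Bra45]{Brauer} R.~Brauer, \emph{A note on systems of homogeneous algebraic equations}, Bull. Amer. Math. Soc. \textbf{51} (1945), 749--755.

\bibitem[Don96]{Don} S.~K.~Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem[GHS03]{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

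\bibitem[Kol96]{Kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM15]{KM} D.~Krashen and E.~Matzri, \emph{Diophantine and cohomological dimensions}, Proc. Amer. Math. Soc. \textbf{143} (2015), 2779--2788.

\bibitem[Lan52]{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952), 373--390.

\bibitem[Mil70]{Milnor} J.~Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. \textbf{9} (1970), 318--344.

\bibitem[Nar60]{Nar} R.~Narasimhan, \emph{Imbedding of holomorphically complete complex spaces}, Amer. J. Math. \textbf{82} (1960), 917--934.

\bibitem[Ser94]{Serre} J.-P.~Serre, \emph{Cohomologie galoisienne}, fifth ed., Lecture Notes in Math. \textbf{5}, Springer, 1994.

\bibitem[Sko72]{Skoda} H.~Skoda, \emph{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{5} (1972), 545--579.

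\bibitem[Tou72]{Tou} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\bibitem[Voe11]{Voe} V.~Voevodsky, \emph{On motivic cohomology with $\mathbf Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011), 401--438.

\end{thebibliography}

\end{document}
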